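\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generic singularities of Birkhoff varieties]{Generic Singularities of Birkhoff Varieties, Tangent Cones and Bruhat Graphs}
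\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cG$ be a simply laced affine Kac--Moody group over $\C$. The Schubert varieties of finite codimension in its flag manifold are known as Birkhoff varieties. They are the closures of the Harder--Narasimhan strata of parabolic bundles on the projective line. We classify the singularities of these varieties at the general points of the components of their singular loci. Each one is a cone, either over the product of a minuscule variety with a projective space, or over an explicit bundle of minuscule varieties on $\PP^1$. The minuscule varieties which appear are indexed by Dynkin diagrams of type $ADE$ with a marked node, and every singular cone on our list occurs. As consequences we obtain the tangent cone and the inverse Kazhdan--Lusztig polynomial at such a point, and an affine form of Peterson's $ADE$ theorem.
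\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\cG$ be a complex Kac--Moody group of type $A_r^{(1)}$, $D_r^{(1)}$ or $E_r^{(1)}$, with maximal torus $T$, opposite Borel subgroups $B$ and $B^-$, and Weyl group $W$. Kashiwara's flag manifold of $\cG$ \cite{kas} is the union of the $B^-$-orbits of its $T$-fixed points $v\in W$. The closure $X^v$ of $B^-v$ is a Schubert variety of codimension $\ell(v)$, called a {\em Birkhoff variety}. If $\cG$ is built from the loop group of $G$, then the $B^-$-orbits are the isomorphism classes of $G$-bundles on $\PP^1$ with flags at $0$ and $\infty$. In type $A$, the $X^v$ include the splitting loci which govern Brill--Noether theory for covers of $\PP^1$ \cite{llv}.

The fixed points of $X^v$ are the $x\ge v$. Near such a point, $X^v$ is the product of the cell $B^-x$ and the {\em slice}
$$S=S(v,x)=X^v\cap Bx,$$
a normal irreducible affine variety of dimension $\ell(x)-\ell(v)$ \cite{ks,ku}. We say that $X^v$ is smooth at $x$ if $S$ is smooth. The components of the singular locus are the $X^x$, where $x$ is minimal among the singular fixed points. We call such an $x$ a {\em minimal singularity}. Its slice has an isolated singular point, the {\em generic singularity} of $X^v$ along $X^x$. Taking $v$ and $x$ in the finite Weyl group, we recover the maximal singularities of ordinary Schubert varieties.

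Generic singularities of Schubert varieties were determined by Brion and Polo \cite{bp} for minuscule and cominuscule $G/P$, by Manivel \cite{man} and Cortez \cite{cor} in type $A$, and by Malkin, Ostrik and Vybornov \cite{mov} for the finite dimensional spherical Schubert varieties in affine Grassmannians. Carrell and Kuttler \cite{ck2} used the Peterson translates of \cite{ck1} to describe the linear span of the tangent cone at a maximal singularity, in all finite types except $G_2$. Our aim is to determine the singularity itself, for every Birkhoff variety of $\cG$.

Let $H$ be a simply laced semi-simple group, possibly trivial, and normalize its roots so that $(\al,\al)=2$. If $\la$ is a dominant weight which is nonzero on each simple factor, let $Y_\la\subset\PP(V_\la)$ be the closed $H$-orbit. Call $\la$ a {\em Dynkin weight} if $(\la,\la)<2$. This says that a new node $\al_0$ with $(\al_0,\al_i)=-(\la,\al_i)$ extends the diagram of $H$ to a connected diagram of type $ADE$. Thus Dynkin weights are minuscule, and they correspond to $ADE$ diagrams with a marked node.

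\begin{definition}\label{scroll}
Let $\la$ be a Dynkin weight and $\Omega$ the set of weights of $V_\la$. Let $d:\Omega\to\Z_{>0}$ be the restriction of an affine function. Assume that $\max d\ge2$ and that
\begin{equation}\label{bal}
|d(\mu)-d(\mu')|\le1\quad\text{whenever $\mu-\mu'$ is a root.}
\end{equation}
The {\em minuscule scroll} $Y(\la,d)$ is the closure of the set of points with homogeneous coordinates
$$[\,y_\mu t^i\,]_{\mu\in\Omega,\ 0\le i\le d(\mu)},\qquad [y]\in Y_\la,\quad t\in\C .$$
It is a fibre bundle over $\PP^1$ with fibre $Y_\la$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $x$ be a minimal singularity of a Birkhoff variety $X^v$. Then the germ $(S,x)$ is analytically isomorphic to the germ at the vertex of the affine cone over a variety $Y$ of one of the following two kinds, where $\la$ is a Dynkin weight:
\begin{itemize}
\item[(a)] a Segre product $Y_\la\times\PP^k$ with $k\ge0$;
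\item[(b)] a minuscule scroll $Y(\la,d)$.
\end{itemize}
\end{theorem}

The list cannot be shortened.

\begin{theorem}\label{exist}
Every cone in Theorem \ref{main}, other than an affine space, is a generic singularity of a Birkhoff variety for the affine group of the marked diagram which defines $\la$.
\end{theorem}

\begin{example}
If $H$ is trivial, then $Y(\la,d)$ is a rational normal curve. If $Y_\la$ is a projective space, it is a rational normal scroll whose degrees differ by at most one. In type $E_8^{(1)}$ one finds the cones over $E_7/P_7\times\PP^k$ and $\mathrm{Gr}(3,8)\times\PP^k$ for all $k$, and over nontrivial bundles on $\PP^1$ with fibre $E_7/P_7$ or $\mathrm{Gr}(3,8)$.
\end{example}

Let $E$ be the set of positive roots $\be$ with $v\le s_\be x<x$. These index the edges of the Bruhat graph going down from $x$, or equivalently the $T$-curves in $S$. Let $\de$ be the minimal positive imaginary root. The first corollary answers, for Birkhoff varieties, the question studied in \cite{ck2}.

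\begin{corollary}\label{tan}
At a minimal singularity, the tangent cone of $S$ is the normal cone over $Y$, and it spans $T_xS$. In case {\rm(a)} the weights of $T_xS$ are the elements of $E$. In case {\rm(b)}, $E$ is a union of pairs $\{\be,\be+d\de\}$, and the weights are the roots $\be+i\de$ with $0\le i\le d$. The inverse Kazhdan--Lusztig polynomial is
$$Q_{v,x}(q)=\sum_{2i\le\dim Y}\bigl(b_{2i}(Y)-b_{2i-2}(Y)\bigr)q^i .$$
\end{corollary}

By a theorem of Peterson, proved in \cite{ck1}, the rationally smooth points of a Schubert variety of finite type $ADE$ are smooth. This fails in affine type, but the failure is confined to codimension two.

\begin{corollary}\label{pet}
A Birkhoff variety $X^v$ is smooth at $x$ if and only if it is rationally smooth at $x$ and no component of its singular locus through $x$ has codimension two in $X^v$.
\end{corollary}

Here is the plan of the proof. Along each $T$-curve we expand the coordinates of $S$ in the local parameters supplied by the Peterson translate. An inequality between roots, modelled on the proof of \cite[Theorem 3.1]{ck2}, shows that one blow-up resolves $S$, provided that monomials of one special form are absent. These are ruled out by a property of the Bruhat graph (\S\ref{cone}). The exceptional divisor is then a smooth $T$-variety whose weights are roots, and we classify these in \S\ref{gen} by means of their lines. The theorems and corollaries are proved in \S\ref{proofs}.

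The passage to reflection subgroups which we use goes back to Dyer \cite{dy} and Billey and Braden \cite{bb}. It is also the main tool in the proof by Gaetz and Gao \cite{gg} of the lookup conjecture discussed in \cite{ck2}. For the singular loci of finite dimensional Schubert varieties of type $A_2^{(1)}$, see \cite{bg}. We do not treat groups which are not simply laced.

\section{Preliminaries}\label{prelim}

Let $\Phi$ be the set of real roots, with $(\be,\be)=2$. The {\em class} $\bar\be$ of $\be$ is its image modulo $\de$ in the finite root system. For $y\in W$, put $N(y)=\{\be>0\mid y^{-1}\be<0\}$. The roots of class $a$ in $N(y)$ form a {\em string} $\be,\be+\de,\dots$, which begins with the least positive root of that class. We call its two ends the {\em bottom} and the {\em top}.

Let $n_a(y)$ be the number of roots of class $a$ in $N(y)$, minus the number of class $-a$. This is the signed number of hyperplanes of class $\pm a$ between the alcoves $e$ and $y$. The following facts are clear from the alcove picture.
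\begin{itemize}
\item The classes which occur in $N(y)$ lie in an open half space. In particular, no two are opposite.
\item If $a$, $b$ and $a+b$ are classes, then $|n_{a+b}-n_a-n_b|\le1$.
\item There is a translation $\tau_a\in W$ with $n_b(\tau_ay)=n_b(y)+(a,b)$ for all $b$.
\item If $\ep$ is the top of a string of $y$ and $a\ne\pm\bar\ep$, then $|n_a(s_\ep y)-n_a(y)|\le1$.
\end{itemize}

Fix $v\le x$ and put $N=N(x)$. The cell $Bx$ is a product of root subgroups, with coordinates $z_\be$ for $\be\in N$. We give $z_\be$ the weight $\be$. The axis $C_\be$ lies in $S$ if and only if $\be\in E$. Transposition in $\cG$ gives an isomorphism $S(v,x)\cong S(v^{-1},x^{-1})$ which replaces $\be$ by $-x^{-1}\be$. It therefore reverses all strings.

Let $F$ be a subspace spanned by real roots, $W_F$ the corresponding reflection subgroup, and $S^F$ the fixed point set in $S$ of the subtorus annihilated by $F$. We identify the coset $W_Fx$ with $W_F$ in such a way that $x$ has inversion set $N\cap F$ \cite{dy}. The fixed points in $Bx$ then form the cell of $x$ in the flag variety of $W_F$. Hence $S^F$ is the union of the slices $S_F(u,x)$ in that flag variety, where $u$ runs over the elements of the coset below $x$ with $u\ge v$.

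If $S\setminus\{x\}$ is smooth, then so is $S^F\setminus\{x\}$. In particular, the irreducible components of $S^F$ meet only at $x$. A plane spanned by real roots has type $A_1\times A_1$ or $A_2$, unless it contains $\de$, in which case it has type $A_1^{(1)}$.

\begin{lemma}\label{rank2}
Suppose $S\setminus\{x\}$ is smooth. Let $\Pi$ be a plane spanned by real roots and $\Sigma$ a component of $S^\Pi$. Then one of the following holds.
\begin{itemize}
\item[(i)] $\Sigma$ is an affine space whose coordinates are the $z_\be$ with $C_\be\subset\Sigma$. If $\de\in\Pi$, these $\be$ either exhaust the string $N\cap\Pi$ or are ends of it.
\item[(ii)] $N\cap\Pi$ is a string of class $a$ and length $n\ge3$, and $\Sigma=S_\Pi(\tau_a^{-1}x,x)$ is the cone over a rational normal curve of degree $n-1$.
\end{itemize}
If $S$ is smooth, $S^\Pi$ is irreducible of type {\rm(i)}. If in addition $N\cap\Pi$ is a string of class $a$ and length at least $3$, and either $\tau_a^{-1}x\ge v$ or $E$ contains an interior root of this string, then every element of $W_\Pi x$ is $\ge v$.
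\end{lemma}

\begin{proof}
In types $A_1\times A_1$ and $A_2$ all slices are smooth. In type $A_1^{(1)}$, let $x$ have length $n$ and let $\Sigma=S_\Pi(u,x)$. If $u=e$ or $\ell(u)\ge n-1$, we are in case (i).

Otherwise, suppose first that $\ell(u)=n-2$. If $u$ is obtained by deleting the first and last letters of $x$, then $\Sigma$ is a smooth surface, whose $T$-curves are given by the two ends of the string. The other element of length $n-2$ is $\tau_a^{-1}x$. Here the cell is $H^1(\PP^1,\OO(-n-1))$, and $\Sigma$ is the classical locus of Hankel matrices of rank at most one. This is case (ii).

Finally, suppose $1\le\ell(u)\le n-3$. Then case (ii) occurs at an element of length $\ell(u)+2$, so $\Sigma$ is singular away from $x$, which is impossible. The last two assertions follow.
\end{proof}

We say that distinct roots $\be,\ga\in E$ are {\em adjacent}, and write $\be\sim\ga$, if $C_\be$ and $C_\ga$ lie in one component of $S^{\spn(\be,\ga)}$.

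\begin{remark}\label{a2}
Suppose $\be,\ga\in E$ and $\al=\ga-\be$ is a positive real root. Then $\be$ and $\al$ are the simple roots of a plane $\Pi$ of type $A_2$. If $\al\in N$, then $s_\ga x$ is the least element of $W_\Pi x$, so $\al,\be,\ga$ lie in $E$ and are pairwise adjacent. If $\al\notin N$, then $\be\in N(s_\ga x)$ and $s_\be s_\ga x$ is the least element. In that case $\be\sim\ga$ if and only if $s_\be s_\ga x\ge v$.
\end{remark}

We will use four theorems from complex geometry.
\begin{itemize}
\item[(S)] (Sato \cite{sa}) Let $I\subset\PP^l\times\PP^m$ be a subvariety for which both projections are projective bundles with fibres of positive dimension. Then $I$ is the whole product, or $l=m$ and $I$ is the incidence divisor $\sum p_iq_i=0$.
\item[(HM)] (Hwang and Mok \cite{hm}) Suppose the tangent bundle of a uniruled projective manifold reduces to a proper connected reductive subgroup of $GL_n$ which acts irreducibly. Then the manifold is an irreducible Hermitian symmetric space.
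\item[(H)] (H\"oring \cite[Theorem 1.4]{ho}) If $Y$ is a rationally connected manifold and $T_Y=\cV_1\oplus\cV_2$ with $\cV_1$ integrable, then this splitting comes from a decomposition $Y=Y_1\times Y_2$.
\item[(G)] (Grauert \cite[\S4, Satz 7]{gr}) Let $Y$ be a smooth compact divisor in a complex manifold, with ample conormal bundle $L$. Suppose $H^1(Y,L^k)=H^1(Y,T_Y\otimes L^k)=0$ for all $k\ge1$. Then a neighborhood of $Y$ is isomorphic to a neighborhood of the zero section of $L^{-1}$.
\end{itemize}
We also use two standard facts about a linear torus action on a connected projective variety. Every nonempty closed stable subset contains a fixed point, and the fixed points together with the $T$-curves form a connected set.

\section{Smooth $T$-Varieties Whose Weights Are Roots}\label{gen}

Call $Y\subset\PP(V)$ {\em admissible} if it is smooth, connected, closed and $T$-stable, and the weights of the $T$-module $V$ are distinct elements of $N$. The fixed points of $Y$ are coordinate points. We call them {\em vertices} and denote them by their weights. The weights of $T_\be Y$ are the $\ep-\be$, where $\ep$ runs over a set $A(\be)$ of weights of $V$.

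Let $T_0$ be the subtorus annihilated by $\de$, and $V_a\subset V$ the sum of the weight spaces of class $a$. Each connected component of $Y^{T_0}$ lies in some $\PP(V_a)$. We call it a {\em $T_0$-component} of class $a$. Recall that a line in $Y$ is {\em free} if its normal bundle is a sum of copies of $\OO$ and $\OO(1)$.

\begin{lemma}\label{match}
Suppose $Y$ is admissible and contains the line through two vertices $\be,\ga$ of different classes. Then this line is free. Moreover, for each $\ep\in A(\be)\setminus\{\ga\}$, either $\ep$ or $\ep+\ga-\be$ lies in $A(\ga)$.
\end{lemma}

\begin{proof}
The normal bundle splits equivariantly, and its summands have degrees $1-k$ with $k\ge0$. A summand of weight $\ep-\be$ at $\be$ has weight $\ep'-\ga$ at $\ga$, where $\ep'=\ep+k(\ga-\be)\in A(\ga)$. The classes of $\ep$ and $\ep'$ are not opposite, so $|\ep'-\ep|^2\le6$. Since $|\ga-\be|^2\ge2$, we get $k\le1$.
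\end{proof}

The next lemma is the description of torus actions of bandwidth one in \cite{orsw}, adapted to our situation. Let $P$ be a $T_0$-component of class $a$. Its normal bundle in $Y$ is $\bigoplus_{c\ne a}N^c(1)$, where $N^c$ is a subbundle of $V_c\otimes\OO_P$.

\begin{lemma}\label{drum}
If $N^c\neq0$, there is a $T_0$-component $P'$ of class $c$ such that
$$I(P,P')=\{(p,q)\in P\times P'\mid \text{the line $pq$ lies in $Y$}\}$$
equals $\PP(N^c)$. The projection of $I(P,P')$ to $P'$ is also a projective bundle, and its fibres are linear subspaces of $P$.
\end{lemma}

\begin{proof}
Let $Y'\supset P$ be the component of the fixed point set of the subtorus of $T_0$ annihilated by $c-a$. No three classes are collinear, so $Y'\subset\PP(V_a\oplus V_c)$. Thus $T_0$ acts on $Y'$ with two fixed components, the source $P$ and a sink $P'$, and the nontrivial orbit closures are lines. The attracting set of $p\in P$ is a smooth cone in $V_c$, hence it is the linear space $N^c_p$. The same argument applies to $P'$.
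\end{proof}

We call $P$ and $P'$ {\em neighbors}. Suppose both are linear spaces. A projective space is a projective bundle only over itself or a point. Together with (S), this shows that
\begin{equation}\label{three}
\begin{gathered}
\text{$I(P,P')$ is the whole product, the incidence divisor,}\\
\text{or the graph of an isomorphism.}
\end{gathered}
\end{equation}

\begin{theorem}\label{linear}
Suppose $Y$ is admissible and all its $T_0$-components are linear spaces. Then $(Y,\OO(1))$ is isomorphic to some $Y_\la$, where $\la$ is minuscule on each simple factor.
\end{theorem}

\begin{proof}
We use induction on $\dim Y$. By (\ref{three}), each $N^c$ restricts on a line of $P$ to a sum of copies of $\OO$ and $\OO(-1)$. Together with Lemma \ref{match}, this shows that all $T$-stable lines are free. The non-free lines form a closed $T$-stable family, so all lines are free.

Consequently the variety $Z_y\subset\PP(T_yY)$ of lines through $y$ varies in a smooth projective family over $Y$. Since $Y$ is rational, it is simply connected. So the connected components $Z_{1,y},\dots,Z_{r,y}$ can be numbered globally.

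Let $\be$ be a vertex on the $T_0$-component $P$. By Lemma \ref{drum}, the $T_0$-components of $Z_\be$ are the linear spaces $\PP(T_\be P)$ and $\PP(N^c_\be)$. Hence $Z_\be$ contains all coordinate points of $\PP(T_\be Y)$, and by induction each $Z_{i,\be}$ is minuscule. For a minuscule variety, $h^0(\OO(1))$ equals the Euler characteristic. So $Z_{i,\be}$ is linearly normal and is spanned by its own vertices. It follows that $T_\be Y$ is the direct sum of the spans of the $Z_{i,\be}$.

Flag varieties are rigid, so $Z_y$ is projectively equivalent to $Z_\be$ for $y$ near $\be$. The $T$-translates of such neighborhoods cover $Y$. Thus all the $Z_y$ are projectively equivalent, and $T_Y=\cV_1\oplus\dots\oplus\cV_r$, where $\cV_i$ is spanned by the $Z_{i,y}$.

Suppose $r>1$, and let $\ell$ be a line of the first family. The positive part of $T_Y|_\ell$ is the affine tangent space to $Z_{1,y}$, so it lies in $\cV_1$. Hence $T_Y/\cV_1$ is trivial on $\ell$. The bracket $\bigwedge^2\cV_1\to T_Y/\cV_1$ therefore kills the ample bundle $T_\ell\otimes\cV_1|_\ell$. The directions $T_\ell$ span $\cV_1$, so $\cV_1$ is integrable. By (H), $Y$ is a product, and induction applies to its factors.

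Suppose $r=1$. If $Z_y=\PP(T_yY)$, then $Y$ is linear. Otherwise the linear automorphisms of the cone over $Z_y$ give a reduction of $T_Y$ as in (HM), so $Y$ is an irreducible Hermitian symmetric space. It contains lines, so $\OO(1)$ generates its Picard group. Odd quadrics of dimension at least three and Lagrangian Grassmannians of rank at least two are excluded, because their $T$-stable lines do not span the tangent space at a fixed point. The remaining spaces are the minuscule varieties of the simply laced groups.
\end{proof}

\begin{lemma}\label{norm}
In Theorem \ref{linear}, assume there are no neighbors $P,P'$ of dimension at least two, with classes satisfying $(a,c)=1$, for which $I(P,P')$ is the incidence divisor. Then $Y\cong Y_{\la'}\times\PP^k$ for a Dynkin weight $\la'$. If the $T_0$-components are points, we may take $k=0$.
\end{lemma}

\begin{proof}
The torus $T$ acts through a maximal torus of the adjoint group of $H$. So there is an affine map $\mu\mapsto c_0+\varphi(\mu)$, with $\varphi$ linear, which sends the weights of $V_\la$ to the classes of the vertices. Here $c_0$ is the mean of these classes, and it is nonzero because they lie in an open half space. Let $\kappa_i$ be the mean of $\frac12|\varphi(\al)|^2$ over the roots $\al$ of the $i$-th factor of $H$. Averaging $|c_0+\varphi(w\la)|^2=2$ over the Weyl group of $H$ gives
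\begin{equation}\label{avg}
\sum_i\kappa_i(\la_i,\la_i)=2-|c_0|^2<2 .
\end{equation}

Each $\varphi(\al)$ is a difference of two classes. So $\kappa_i\ge1$ if $T_0$ has only isolated fixed points on the factor $Y_i$. Since the $T_0$-components of $Y$ are linear, this holds for all factors but at most one. If the remaining factor is a projective space, we take it to be $\PP^k$. It therefore suffices to show that $\kappa_i\ge1$ whenever $Y_i$ is not a projective space.

Such a $Y_i$ contains a smooth quadric $Q$ of dimension $2m\ge4$, stable under the maximal torus, with weights $\mu_0\pm e_j$ for $0\le j\le m$. The $\pm e_j\pm e_l$ with $j\ne l$ are roots, and opposite vertices of $Q$ are not joined by a line of $Y$. All classes have the same length, so $\rho^2=|\varphi(e_j)|^2$ is independent of $j$. It equals the mean of $\frac12|\varphi(\al)|^2$ over the roots $\pm e_j\pm e_l$. Thus $\kappa_i$ is the mean of $\rho^2$ over the Weyl translates of $Q$.

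Now $4\rho^2$ is the squared distance between two classes, so it is an even integer. It is not $0$, for then $Q$ would lie in a linear $T_0$-component. Suppose it is $2$. Then the vertices of $Q$ have only two classes $a,c$, and $(a,c)=1$. They lie on neighbors $P,P'$ of dimension at least $m$, and $I(P,P')$ is neither the product nor a graph. This contradicts (\ref{three}) and our assumption. Hence $\rho^2\ge1$.
\end{proof}

\begin{theorem}\label{bundle}
Suppose $Y$ is admissible and each $T_0$-component is either a linear space or a rational normal curve spanned by consecutive roots of a string. Suppose that some component is a curve of degree at least two. Then $Y\cong Y(\la,d)$, where $\la$ and $d$ satisfy all the conditions of Definition \ref{scroll} except perhaps {\rm(\ref{bal})}. The $T_0$-components are rational normal curves of degrees $d(\mu)\ge1$, spanned by consecutive roots, and each $I(P,P')$ is a graph.
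\end{theorem}

\begin{proof}
Call a $T_0$-component $P$ {\em regular} if it is a rational normal curve of degree at least one, spanned by consecutive roots, and $I(P,P')$ is the graph of an isomorphism for every neighbor $P'$. A regular component has two vertices, its top and its bottom. Its neighbors are again curves spanned by consecutive roots. Lines join top to top and bottom to bottom.

\medskip
{\bf Step 1.} {\em All $T_0$-components are regular.} If $P$ is a curve of degree at least two, its linear subspaces are points, so $I(P,P')\cong P'$. This is a projective bundle over $P$, so $P'\cong P$. Thus $P$ is regular. By connectedness, it remains to show that a line $P'$ which is a neighbor of a regular $P$ is regular.

If it is not, then by (\ref{three}) there is a neighbor $P''$ of $P'$ with $I(P',P'')=P'\times P''$. Let $\be,\be'$ be the top and bottom of $P$, and $\ga,\ga'=\ga-\de$ those of $P'$. Let $\ep$ be a vertex of $P''$. The classes of $\be,\ga,\ep$ are distinct, and $\ga,\ga'\in A(\ep)$. Since $P$ is regular, $\ep$ does not lie in both $A(\be)$ and $A(\be')$. By symmetry, assume $\ep\notin A(\be)$. We apply Lemma \ref{match} four times.

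Along $\ga\be$, we get $\eta:=\ep+\be-\ga\in A(\be)$. So $\eta$ is the top of a neighbor of $P$, and $\be$ is the only root of its class in $A(\eta)$. Along $\ga\ep$, starting from $\be\in A(\ga)$, we get $\eta\in A(\ep)$. Along $\ep\eta$, we find that $\ga'$ or $\be-\de$ lies in $A(\eta)$, and it must be $\ga'$. Along $\eta\be$, we find that $\ga'$ or $\ga'+\be-\eta$ lies in $A(\be)$, and it cannot be $\ga'$. Thus $\bar\ga+(\bar\be-\bar\eta)$ and $\bar\ga-(\bar\be-\bar\eta)=\bar\ep$ are both classes. Since $\bar\be\neq\bar\eta$, this gives three collinear classes, which is absurd.

\medskip
{\bf Step 2.} {\em There is a smooth morphism $\psi:Y\to\PP^1$.} Let $P$ be a component of class $a$ and degree at least two. It is the source of a one-parameter subgroup of $T_0$. So the linear projection to $\PP(V_a)$ induces a rational map $\psi:Y\dashrightarrow P\cong\PP^1$. This map is given by $T$-eigensections $s_0,s_1$ of a line bundle $M$, with no common divisor. We may assume that $s_0\ne0$ at the top of $P$ and $s_1\ne0$ at the bottom.

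The curve $P$ contains no line, so $\psi$ contracts every line which is not contained in the center of projection. A free line can be moved out of this center and off the base locus. Hence $M$ has degree zero on every free line. By Lemma \ref{match}, the fibres of $M$ at all tops therefore have the same weight.

At a top $\ga$, the tangent weights lie in an open half space. The only monomials in the local coordinates which are $T_0$-invariant are the powers of the coordinate along the $T_0$-component. Comparing weights, we see that near $\ga$ the section $s_0$ is a nonzero constant and $s_1$ is a nonzero multiple of that coordinate. The same holds at the bottoms, with $s_0$ and $s_1$ exchanged. So $\psi$ is defined and smooth at every fixed point, and hence everywhere.

\medskip
{\bf Step 3.} The fibre containing the tops is connected and admissible, and its $T_0$-components are points. By Theorem \ref{linear} and Lemma \ref{norm}, it is $Y_\la$ for a Dynkin weight $\la$. The same argument applies to the fibre containing the bottoms. By rigidity and the $T$-action, all fibres are isomorphic, so $\psi$ is a fibre bundle whose group is the adjoint group of $H$.

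The torus $T_0$ acts on the fibres with isolated fixed points, so its centralizer is a maximal torus. The structure group reduces to this torus. Therefore $\psi_*\OO(1)=\bigoplus_\mu\OO(d(\mu))$ for an affine function $d$, and $Y\cong Y(\la,d)$.
\end{proof}

\section{The Tangent Cone at a Minimal Singularity}\label{cone}

In this section, $x$ is a minimal singularity of $X^v$. We begin with a property of the Bruhat graph.

\begin{lemma}\label{triangle}
Suppose $\be,\mu,\ga\in E$ satisfy $\bar\ga=\bar\be+\bar\mu$. If $\be\sim\ga$ and $\mu\sim\ga$, then $\be\sim\mu$.
\end{lemma}

\begin{proof}
Write $\ga=\be+\mu+i\de$. The case $i=0$ is covered by Remark \ref{a2}. By transposition we may assume $i>0$. The roots $\be,\mu$ are the simple roots of a plane $\Pi$ of type $A_2$, and $x$ is the largest element of $W_\Pi x$. So it suffices to show that $s_\be s_\mu x\ge v$ or $s_\mu s_\be x\ge v$.

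Put $y=s_\ga x$, and note that $X^v$ is smooth at $y$. By Remark \ref{a2}, both $s_\be y$ and $s_\mu y$ are $\ge v$. We claim that $s_\be s_\mu y\ge v$ or $s_\mu s_\be y\ge v$. If $\be,\mu\in N(y)$, this holds because $S(v,y)^\Pi$ is irreducible. If, say, $\be\notin N(y)$, then $y$ corresponds to $e$, $s_\mu$ or $s_\mu s_\be$ in $W_\Pi$. In each case $s_\mu s_\be y\ge s_\mu y$. This proves the claim. By symmetry, assume that $w=s_\be s_\mu y\ge v$.

Put $\tilde x=s_\be s_\mu x$ and $\be'=\be-i\de$. Then $s_\be s_\mu\ga=-\be'$, so $w=s_{\be'}\tilde x$ and $\tilde x^{-1}\be'=-x^{-1}\ga>0$. If $\be'<0$, it follows that $\tilde x>w\ge v$, and we are done.

Suppose $\be'>0$. Put $y'=s_\mu x$ and $a=\bar\be$. Since $y'^{-1}(\be+i\de)=x^{-1}\ga<0$, the string of class $a$ in $N(y')$ contains all the roots from $\be-i\de$ to $\be+i\de$. Thus $n_a(y')\ge2i+1$. Now $w=s_{\be'}s_\be y'=\tau_a^{-i}y'$, so $\tau_a^{-1}y'\ge w\ge v$. As $X^v$ is smooth at $y'$, the last part of Lemma \ref{rank2} gives $\tilde x=s_\be y'\ge v$.
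\end{proof}

For $\be\in E$, we define a set $A(\be)\subset N$ as follows. For each plane $\Pi\ni\be$, let $\Sigma$ be the component of $S^\Pi$ containing $C_\be$. In case (i) of Lemma \ref{rank2}, put into $A(\be)$ all $\ga\neq\be$ with $C_\ga\subset\Sigma$. In case (ii), put in the root next to $\be$ in the string. Then $\be$ and the elements of $A(\be)$ are the weights of the Peterson translate of $S$ along $C_\be$.

At a point of $C_\be\setminus\{x\}$, decompose the tangent space of $S$ under the subtorus annihilated by $\be$. Each nonzero weight space is tangent to one of the $S^\Pi$. Hence $t=z_\be$ and the $z_\ga$, $\ga\in A(\be)$, are local coordinates along $C_\be\setminus\{x\}$. So every coordinate $z_\mu$, $\mu\in N$, has an expansion on $S$ of the form
\begin{equation}\label{expand}
z_\mu=\sum c_m\,t^k\prod_{\ga\in A(\be)}z_\ga^{m_\ga},\qquad \mu=k\be+\sum m_\ga\ga,
\end{equation}
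where $m_\ga\ge0$ and $k\in\Z$.

\begin{lemma}\label{degree}
Every monomial occurring in {\rm(\ref{expand})} has total degree $k+\sum m_\ga\ge1$.
\end{lemma}

\begin{proof}
Pairing with $\be$ gives
$$2\Bigl(k+\sum m_\ga\Bigr)=(\mu,\be)+\sum m_\ga\bigl(2-(\ga,\be)\bigr).$$
If all the $\ga$ in the monomial have the class of $\be$, then so does $\mu$, and the degree is $1$. Otherwise the last sum is at least $1$, while $(\mu,\be)\ge-1$. So the lemma can fail only if $(\mu,\be)=-1$ and the monomial has a single factor $z_\ga$ outside the class of $\be$, with $(\ga,\be)=1$. Then $\ga\in E$ and $\ga\sim\be$. The classes $a=\bar\be$, $b=\bar\mu$ and $c=\bar\ga$ satisfy $c=a+b$.

Suppose such a monomial occurs, and put $F=\spn(\be,\ga,\de)$. The roots of $N\cap F$ have classes $a$, $b$ and $c$. Let $D$ be the set of roots of class $b$ in $A(\ga)$. By Lemma \ref{triangle}, $D\subset A(\be)$.

The component of $S^{\spn(\be,\ga)}$ through $C_\be$ contains a $T$-stable plane $\Sigma$, with coordinates $z_\be,z_\ga$, on which all $z_\nu$ with $\nu\in D$ vanish. These functions have independent differentials on $S^F$ along $C_\be\setminus\{x\}$ and $C_\ga\setminus\{x\}$, and hence along all of $\Sigma\setminus\{x\}$. Their zero set in $S^F$ is therefore smooth along the connected set $\Sigma\setminus\{x\}$. Let $Z$ be its unique component containing $\Sigma$.

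Now expand $z_\mu|_{S^F}$ along $C_\ga$. Modulo $c$ we have $b\equiv-a$, so every monomial has a factor $z_\nu$ with $\nu\in D$. Thus $z_\mu$ vanishes on $Z$. It follows that every monomial in the expansion of $z_\mu|_{S^F}$ along $C_\be$ also has such a factor. But our monomial involves only the classes $a$ and $c$. This is a contradiction.
\end{proof}

\begin{theorem}\label{blowup}
Let $\tilde S$ be the normalized blow-up of $S$ at $x$. Then $\tilde S$ is smooth. The exceptional divisor $Y$ is smooth and reduced, and it embeds as an admissible subvariety of $\PP(T_xS)$ with conormal bundle $\OO(1)$. Its set of vertices is $E$, and the two meanings of $A(\be)$ agree. Its $T_0$-components are the projectivized tangent cones of the varieties $\Sigma$ in Lemma \ref{rank2} with $\de\in\Pi$.
\end{theorem}

\begin{proof}
Let $\be\in E$, and put $r_\ga=z_\ga/t$ for $\ga\in A(\be)$. By Lemma \ref{degree}, each $z_\mu/t$ is a power series in $t$ and the $r_\ga$. So the coordinate ring of the chart $t\neq0$ of the blow-up embeds in $\C[[t,r]]$, and so does its normalization.

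This defines a fixed point $p_\be\in\tilde S$, which lies on the strict transform of $C_\be$. The completed local ring at $p_\be$ is a domain of dimension $\dim S$ which surjects onto $\C[[t,r]]$. It is therefore equal to $\C[[t,r]]$. Thus $\tilde S$ is smooth at $p_\be$, and $Y$ is given there by $t=0$. The tangent weights of $Y$ at $p_\be$ are the $\ga-\be$, so $p_\be$ is an isolated fixed point.

A $T$-curve in $Y$ through $p_\be$ is fixed by the subtorus annihilated by some plane $\Pi=\spn(\be,\ga)$. So it lies in the strict transform of a component $\Sigma$ of $S^\Pi$. By Lemma \ref{rank2}, the blow-up of $\Sigma$ at $x$ is smooth, so it is isomorphic to this strict transform. All its fixed points lie on strict transforms of $T$-curves. Hence the other end of our curve is again one of the points $p_\ga$.

Since $S$ is normal, $Y$ is connected. It follows that the $p_\be$ are all the fixed points of $Y$. So $\tilde S$ and $Y$ are smooth.

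The finite map $Y\to\PP(T_xS)$ sends $p_\be$ to the coordinate point $\be$. It is injective on fixed points and is an immersion at each of them. The locus in the image over which it is not an isomorphism is closed and $T$-stable and has no fixed point, so it is empty. The last assertion follows from the description of the strict transforms given above.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{exist}}\label{proofs}

Let $Y$ be as in Theorem \ref{blowup}. To apply the results of \S\ref{gen}, we need two more restrictions, both of which come from the Bruhat order.

\begin{lemma}\label{noquadric}
If all $T_0$-components of $Y$ are linear, then the hypothesis of Lemma \ref{norm} holds.
\end{lemma}

\begin{proof}
Suppose $P$ and $P'$ violate it, and have dimension $m\ge2$. By Lemma \ref{rank2}, their vertices are whole strings $\be_0,\dots,\be_m$ and $\ga_0,\dots,\ga_m$, which we list in increasing order. The incidence divisor is defined by a $T$-eigenvector, so $\be_j\sim\ga_l$ exactly when $j+l\ne m$. The root $\al=\ga_j-\be_j$ is independent of $j$. Exchanging $P$ and $P'$ if necessary, we may assume $\al>0$.

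Suppose $\al\in N$. By Remark \ref{a2}, $\al$ is adjacent to all the $\be_j$ and $\ga_j$. The two strings have the same length, so $n_{\bar\al}(x)=1$. Let $F=\spn(\al,\be_0,\de)$. The component of $S^F$ containing $C_\al$ and $C_{\be_0}$ then has dimension $2m+3$ along the first curve and $2m+2$ along the second. This is impossible.

So $\al\notin N$, and each $\ga_m-\be_j=\al+(m-j)\de$ is a positive root outside $N$. Put $y=s_{\ga_m}x$. By Remark \ref{a2}, all the $\be_j$ lie in $N(y)$, and $s_{\be_j}y\ge v$ exactly when $j\ne0$. But $\be_1$ is an interior root of its string in $N(y)$, and $X^v$ is smooth at $y$. This contradicts Lemma \ref{rank2}.
\end{proof}

\begin{lemma}\label{balanced}
If $Y$ is as in Theorem \ref{bundle}, then {\rm(\ref{bal})} holds.
\end{lemma}

\begin{proof}
By Lemma \ref{rank2} and Theorem \ref{bundle}, each $T_0$-component is spanned by a whole string. A component of class $a$ thus has degree $n_a(x)-1\ge1$. Moreover, for $\ep\in E$, the set $A(\ep)$ contains at most one root of each class.

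Let $P$ and $P'$ be neighbors of classes $a$ and $c$. We may assume that $n_a(x)\ge4$, and we must show that $|n_a(x)-n_c(x)|\le1$. Let $F$ be spanned by $\de$ and the roots of classes $a$ and $c$. Put $x'=\tau_a^{-1}x$. The cone $\Sigma$ over $P$ lies in a component $S_F(u,x)$ of $S^F$, where $u\le x'$. This component has dimension $2$ plus the number of neighbors of $P$ with roots in $F$.

\medskip
{\bf Case 1.} $u=x'$. The length of $y$ in $W_F$ is the sum of the $|n_b(y)|$ over the classes $\pm b$ in $F$. The lengths of $x$ and $x'$ differ by at least $3$. This forces $a=b+b'$ with $n_b(x),n_{b'}(x)\ge1$, and the difference is then $4$. So $P$ has neighbors of both classes $b$ and $b'$, and hence $n_b(x),n_{b'}(x)\ge2$.

The element $y=\tau_{b'}^{-1}x=\tau_bx'$ satisfies $x'<y<x$ and $n_b(y)\ge3$. By Lemma \ref{rank2}, the whole coset of $y$ under the reflections of class $b$ is $\ge v$. Since $n_b(x')\ge1$, this coset contains an element below $x'$. So $S_F(x',x)$ is not a component, and Case 1 does not occur.

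\medskip
{\bf Case 2.} $u<x'$. There is then a root $\rho\in N(x')\cap F$ with $s_\rho x'\ge v$. Its class $b$ is not $\pm a$, since $\Sigma$ is a component of the fixed point set for its own plane. We may take $\rho$ to be an end of its string, and by transposition we may assume it is the top.

Suppose $n_b(x)\ge1$. Then $\ep=\tau_a\rho$ is the top of a string of $x$, and $y=s_\ep x$ satisfies $n_a(y)\ge3$. Also $y>\tau_a^{-1}y=s_\rho x'\ge v$. By Lemma \ref{rank2}, there are at least three roots $\rho'\in N(y)$ of class $a$ with $s_{\rho'}y\ge v$. The planes $\spn(\ep,\rho')$ are distinct, and each of them contains an element of $A(\ep)$, of class $\pm a$ or $\pm s_\ep a$. But only two of these classes occur in $N$, so $A(\ep)$ has at most two such elements. This is a contradiction.

Therefore $n_b(x)\le0<n_b(x')=n_b(x)-(a,b)$. This means that $n_b(x)=0$ and $(a,b)=-1$. The only classes in $N\cap F$ are then $a$ and $a+b$. So $c=a+b$ and $|n_c(x)-n_a(x)|\le1$.
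\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If all $T_0$-components of $Y$ are linear, then $Y$ has the form (a), by Theorem \ref{linear} and Lemmas \ref{norm} and \ref{noquadric}. Otherwise it has the form (b), by Theorem \ref{bundle} and Lemma \ref{balanced}. Put $L=\OO(1)$. We check the hypotheses of (G).

In case (a) they follow from Bott's theorem. In case (b), Bott's theorem shows that the higher direct images under $\psi$ of $L^k$ and $T_{Y/\PP^1}\otimes L^k$ vanish. The bundle $\psi_*L^k$ is a sum of line bundles of degree at least $k$. Again by Bott's theorem, $H^0(Y_\la,T_{Y_\la}\otimes L^k)$ is a quotient of $\mathrm{Lie}(H)\otimes H^0(Y_\la,L^k)$. So (\ref{bal}) shows that $\psi_*(T_{Y/\PP^1}\otimes L^k)$ is a sum of line bundles of degree at least $k-1$. The required vanishing follows from the exact sequence
$$0\to T_{Y/\PP^1}\to T_Y\to\psi^*\OO(2)\to0.$$

By (G), the germ $(S,x)$ is isomorphic to the germ of $\mathrm{Spec}\bigoplus_kH^0(Y,L^k)$ at its vertex. This ring is generated in degree one. That is classical in case (a), and it follows by taking direct images in case (b). So it is the coordinate ring of the cone over $Y$.
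\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $G$ be the adjoint group of the marked diagram, $\al_0$ the marked root, and $K$ the Levi subgroup given by the other nodes. We identify roots with coroots. Let $\Phi_K$ and $Q_K$ be the roots and the root lattice of $K$, and let $\Phi_1$ be the set of roots with $\al_0$-coefficient one. The root spaces for $\Phi_1$ form a $K$-module whose closed orbit in projective space is $Y_\la$. Put $D=\dim Y_\la$. Then $D$ is the number of positive $b\in\Phi_K$ with $(b,\al_0)=-1$. The sum $2\rho'$ of the positive roots outside $\Phi_K$ is orthogonal to $Q_K$, and $(2\rho',\al_0)=2+D$.

The $G$-bundles $\mathcal E_\eta$ on $\PP^1$ are indexed by the dominant coweights $\eta$ \cite{ra}. The stratum of $\eta$ has codimension
$$h(\eta)=\sum_{\al>0}\max\bigl((\al,\eta)-1,0\bigr),$$
and it lies in the closure of the stratum of $\eta'$ if and only if $\eta\ge\eta'$. These closures pull back to Birkhoff varieties, with the same singularities. The slice of the closure of $\eta'$ at $\eta$ lies in a cell with tangent space $H^1(\ad\mathcal E_\eta)$, to which each positive root $\al$ contributes a string of length $\max((\al,\eta)-1,0)$.

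(a) Let $\eta$ be $k+2$ times the fundamental coweight of $\al_0$. Put $\eta'=\eta-m\al_0$, where $m=\lfloor k/2\rfloor+1$. Then $\eta'$ is dominant, and
$$h(\eta)-h(\eta')=m(2+D)-(m-1)D-(2m-k-1)=k+1+D .$$
The slice contains the affine space $\C^{k+1}$ given by the string of $\al_0$, and it is stable under $K$. So it contains the exponential of the cone over $Y_\la\times\PP^k$. The dimensions agree, so the two are equal.

(b) After conjugating by the Weyl group of $K$, we can write $d(a)=(a,\eta)-2$ for $a\in\Phi_1$. Here $\eta$ is a dominant coweight with $(b,\eta)\le1$ for all $b\in\Phi_K$. Let $\eta'$ be the least $K$-dominant element of $\eta-\al_0+Q_K$. Any dominant $\mu$ with $\eta'\le\mu<\eta$ lies in this coset, and satisfies $(\al_0,\mu)\ge(\al_0,\eta)-2\ge1$. The same inequality shows that $\eta'$ is dominant. Hence $h(\eta)-h(\eta')=2+D$, while
$$h(\mu)-h(\eta')=\sum_{0<b\in\Phi_K}\max\bigl((b,\mu)-1,0\bigr).$$
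The right side is the dimension of the part of the cell at $\mu$ which comes from $K$. This part lies in the slice, because $\eta'$ is the generic $K$-bundle of its degree. So the slice at $\mu$ is an affine space. Thus the slice at $\eta$ is smooth away from its fixed point.

For each $a\in\Phi_1$, the slice at $\eta$ contains the cone over the rational normal curve of degree $d(a)$ in the string of $a$. Its points are the classes in $H^1(\ad\mathcal E_\eta)$ given by a root vector of weight $a$ at a point $t\in\PP^1$. The tangent cone of the slice is stable under the automorphisms of the $K$-bundle $\mathcal E_\eta$. Their values at $t$ form a parabolic subgroup of $K$, which has a dense orbit in $Y_\la$ through one of these root vectors.

So the projectivized tangent cone contains $Y(\la,d)$, which has the same dimension $D+1$ and is not linear. The slice is therefore singular. By Theorem \ref{blowup} we have $Y=Y(\la,d)$, and the proof of Theorem \ref{main} identifies the germ.
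\end{proof}

\begin{proof}[Proof of Corollaries \ref{tan} and \ref{pet}]
By Theorem \ref{main}, the tangent cone is the cone over $Y$, and $\dim T_xS=h^0(Y,L)$. In case (a) this is the number of vertices of $Y$. In case (b) it is $\sum_\mu(d(\mu)+1)$, the total length of the strings spanned by the $T_0$-components. This gives the weights of $T_xS$. The polynomial $Q_{v,x}$ records the local intersection cohomology of $X^v$ at $x$ \cite{kt}. For a cone, this is the primitive cohomology of $Y$. Corollary \ref{tan} follows.

Now suppose $X^v$ is rationally smooth but singular at $x$, and choose a minimal singularity $y\le x$. The slice at $y$ is rationally smooth, so the corresponding $Y$ has the Betti numbers of a projective space. Comparing the Euler characteristic with the dimension, we find that $Y$ is linear in case (a), which is impossible, and that $Y_\la$ is a point in case (b). So $Y$ is a curve, and $X^y$ has codimension two in $X^v$. The converse is clear.
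\end{proof}

\begin{remark}
If $v$ and $x$ lie in the finite Weyl group, then all strings have length one, and the $T_0$-components of $Y$ are points. So for Schubert varieties of finite type $ADE$, only the cones over the varieties $Y_\la$ remain. In type $A$ these include the rank one matrices and the odd dimensional quadratic cones found in \cite{man,cor}.
\end{remark}

\end{document}
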